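\documentclass[12pt]{amsart}

\usepackage{fullpage, amsmath, amssymb, mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\def\bA{\mathbb{A}}
\def\bC{\mathbb{C}}
\def\bD{\mathbb{D}}
\def\bG{\mathbb{G}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bZ{\mathbb{Z}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cQ{\mathcal{Q}}
\def\sS{\mathscr{S}}
\def\cHom{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
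\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Dmod}{Dmod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Isolated points of cohomology jump loci and geometric origin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Absolute set, cohomology jump locus, local system of geometric origin, rigid local system, Hecke functor.}

\begin{abstract}
In rank one, the isolated points of cohomology jump loci are torsion, by a theorem of Simpson. In higher rank, the conjecture of Budur and Wang on absolute sets predicts that they are of geometric origin. We prove this for all jump loci defined by the six operations, in every rank on every smooth complex curve, and in rank two on every smooth quasi-projective variety. No rigidity is assumed, and every semisimple local system of geometric origin is such a point. More generally, the result holds for every local system that can be built by the six operations from arbitrary local systems on projective curves. In particular, Simpson's conjecture that rigid local systems are of geometric origin holds for this class, in any dimension.
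\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex quasi-projective variety, and let $M_B(X,r)$ be the moduli space of semisimple complex local systems of rank $r$ on $X$. Simpson \cite{S1} conjectured that rigid local systems are of geometric origin. Rigidity is only one way of singling out a point of $M_B(X,r)$. One can also ask that some cohomology group built from the local system be larger than it is for the nearby ones. The theory of absolute sets \cite{S2, BW} covers conditions of this kind, and predicts that they too can only single out local systems of geometric origin. In the numbering of \cite{BLW}, this is part A3 of the conjecture of Budur and Wang:

\begin{conj}\label{conjA3}
The absolute $\bar\bQ$-points of $M_B(X,r)$ are exactly the local systems of geometric origin.
\end{conj}

This is known for $r=1$, and on affine tori and abelian varieties \cite{BW}. Budur, Lerer and Wang \cite{BLW} showed that for cohomologically rigid local systems it is equivalent to Simpson's conjecture, and deduced it for such local systems when $X$ is a curve or $r=2$. The purpose of this article is to go beyond rigid local systems.

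By an \emph{operation} we mean an expression $\Theta(L)$ built from a variable $L$ and from simple perverse sheaves of geometric origin by means of the six operations, see Definition \ref{defOp}. A typical one is
$$
\Theta(L)=R\Gamma\big(Y,\;M\otimes f_1^*L\otimes\dots\otimes f_a^*L\otimes g_1^*L^\vee\otimes\dots\otimes g_b^*L^\vee\big),
$$
where $f_i,g_j:Y\to X$ are morphisms and $M$ is of geometric origin. A \emph{jump locus} is a finite Boolean combination of sets of the form
$$
\{L\in M_B(X,r)\mid \dim H^i(\Theta(L))\ge k\}.
$$
We say that $L$ is \emph{isolated} if it is an isolated point of some jump locus. Jump loci are absolute $\bar\bQ$-constructible by \cite{BW}, so the conjecture of Budur and Wang predicts that isolated local systems are of geometric origin. Our first result confirms this on curves.

\begin{theorem}\label{thmCurve}
Let $X$ be a smooth complex algebraic curve and $r\ge 1$. A point of $M_B(X,r)$ is of geometric origin if and only if it is isolated.
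\end{theorem}

Rigid local systems are isolated, so this contains the theorem of Katz \cite{K}. On a curve of genus at least two, however, no local system of rank at least two is rigid, while Theorem \ref{thmCurve} characterizes all those of geometric origin. For a concrete case, let $f,g:Y\to X$ be non-constant morphisms of curves. Two semisimple local systems $A,B$ are isomorphic if and only if $\Hom(A,B)$, $\End(A)$ and $\End(B)$ have the same dimension. Hence the solutions of $f^*L\simeq g^*L$ form a jump locus, and every isolated solution is of geometric origin.

In higher dimension we have:

\begin{theorem}\label{thmRk2}
Let $X$ be a smooth complex quasi-projective variety. Assume that $r\le 2$, or that $X$ is projective and is dominated by a product of curves via a rational map. Then a point of $M_B(X,r)$ is of geometric origin if and only if it is isolated.
\end{theorem}

Both theorems come from one statement. We say that a local system is \emph{of curve origin} if it can be obtained from local systems on smooth projective curves by repeatedly applying the six operations and taking constituents, see Definition \ref{defOrigin}. The local systems on the curves are arbitrary. They move in continuous families, and in general they are neither defined over a number field nor variations of Hodge structure. The main result is:

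\begin{theorem}\label{thmMain}
Let $X$ be a smooth complex quasi-projective variety. A point of $M_B(X,r)$ is of geometric origin if and only if it is isolated and of curve origin.
\end{theorem}

A consequence is Simpson's conjecture for this class, with no restriction on rank or dimension:

\begin{theorem}\label{thmRigid}
Let $L$ be an irreducible rigid local system on a smooth complex quasi-projective variety, with determinant of finite order and quasi-unipotent monodromy at infinity. If $L$ is of curve origin, then it is of geometric origin.
\end{theorem}

For the proofs we use the spectral action of Drinfeld and Gaitsgory, by which quasi-coherent sheaves on the de Rham moduli stack of a projective curve act on $\cD$-modules on its stack of bundles. The idea of deducing geometric origin from this action is due to F\ae rgeman \cite{F}. He extended Katz's theorem to rigid $G$-local systems on curves by splitting off a Hecke eigensheaf from a $\cD$-module of geometric origin, and the last two steps of the proof of Proposition \ref{propHecke} adapt his argument. Three further ingredients are needed here. First, a closed jump locus is the support of a Schur functor of the complex defining it, and this Schur functor acts through Hecke functors with kernels of geometric origin. Second, Katz's middle convolution can be used to remove all Jordan blocks at infinity, so that only the unramified theory is required. Third, we write the given local system as a direct summand of a transform of local systems on one projective curve, with ranks as small as possible. Lifting idempotents, we then show that it stays constant along whole connected components of a suitable jump locus of that curve.

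In rank one, geometric origin means finite order, and Theorem \ref{thmRk2} is due to Simpson \cite{S2} and Budur--Wang \cite{BW}. Schnell's study \cite{Sc} of jump loci through the Fourier--Mukai transform is the abelian counterpart of Section \ref{secDR}. Earlier cases of Simpson's conjecture in higher dimension concern rank two \cite{CS} and rank three \cite{LS, MW}, and we use \cite{CS} for Theorem \ref{thmRk2}. The structure of the classical jump loci in rank two on projective varieties is studied in \cite{T}.

We do not prove Simpson's conjecture in general. By Theorem \ref{thmRigid} it is equivalent to the assertion that the rigid local systems in question are of curve origin, which we cannot decide. Nor do we prove Conjecture \ref{conjA3} for arbitrary absolute points, where already the case of rank one rests on transcendence theory. Finally, our operations do not include the truncation and nearby cycle functors that are also allowed in \cite{BW}.

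\section{Notation}\label{secNot}

The schemes on which we consider constructible sheaves are quasi-projective over $\bC$. Varieties are irreducible, and a \emph{curve} is a smooth variety of dimension one. We write $D(Y)$ for the bounded derived category of constructible sheaves of complex vector spaces on $Y$. The six operations $f^*,f_*,f^!,f_!,\otimes,\cHom$ are derived, and $\bD$ is Verdier duality. For a complex $K$ of vector spaces we put $h^i(K)=\dim H^i(K)$ and $b(K)=\sum_i h^i(K)$.

A \emph{constituent} of $K\in D(Y)$ is a simple subquotient of one of its perverse cohomology sheaves. Local systems are placed in degree $0$. When speaking of constituents on a smooth variety $X$, we identify an irreducible local system $N$ with $N[\dim X]$. If the cohomology sheaves of $K$ are locally constant on a dense open $U\subset X$, then $N$ is a constituent of $K$ if and only if $N|_U$ is a subquotient of one of them.

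\begin{defn}\label{defOrigin}
Let $\sS$ be a class of simple perverse sheaves on various schemes. We denote by $\langle\sS\rangle$ the smallest class of simple perverse sheaves which contains $\sS$ and the constant sheaf on a point, and which contains every constituent of the result of applying one of the six operations to its members. A complex \emph{lies in} $\langle\sS\rangle$ if all its constituents do.

(1) A complex is \emph{of geometric origin} if it lies in $\langle\emptyset\rangle$, see \cite[6.2.4]{BBD}.

(2) A complex is \emph{of curve origin} if it lies in $\langle\sS\rangle$, where $\sS$ is the class of all irreducible local systems on all projective curves.
\end{defn}

The complexes lying in $\langle\sS\rangle$ are stable under cones, direct summands, $\bD$, and the six operations. An irreducible local system on a smooth variety is of geometric origin if and only if, on some dense open subset, it is a direct summand of $R^if_*\bC$ for a smooth projective morphism $f$; see for example \cite[\S 5]{F}.

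\begin{lemma}\label{lemDesc}
Let $g:Y\to X$ be a dominant morphism of smooth varieties, and let $N$ be an irreducible local system on $X$. If $g^*N$ has a non-zero quotient local system lying in $\langle\sS\rangle$, then $N$ lies in $\langle\sS\rangle$.
\end{lemma}

\begin{proof}
Let $I$ be the quotient. The adjoint map $N\to\cH^0(g_*I)$ is non-zero on every dense open $U\subset X$, because $g^{-1}(U)$ is non-empty. Taking $U$ so small that the cohomology sheaves of $g_*I$ are locally constant on it, we see that $N$ is a constituent of $g_*I$.
\end{proof}

We call a local system on $X$ \emph{quasi-unipotent} if its pullback to every curve has quasi-unipotent local monodromy at all the points at infinity. This property is preserved by pullbacks, tensor products, subquotients, and direct images under finite \'etale maps.

\section{Jump loci}\label{secJump}

In this section we define isolated local systems and establish their first properties. Let $X$ be a smooth variety. We write $R_B(X,r)$ for the set of representations of $\pi_1(X)$ in $\GL_r(\bC)$, with its Zariski topology, and $M_B(X,r)$ for its GIT quotient by conjugation. A point of $M_B(X,r)$ is always identified with the corresponding semisimple local system.

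\subsection{Families}
Let $\Gamma=\Spec B$ be a smooth affine variety. A \emph{family} on $Y$ over $\Gamma$ is a bounded constructible complex $K$ of sheaves of $B$-modules on $Y$. Its fiber at $\gamma\in\Gamma(\bC)$ is $K_\gamma=K\otimes^L_B\bC(\gamma)\in D(Y)$. The six operations are defined on families and commute with taking fibers, see \cite[\S 5]{BW}. A family on a point is a perfect complex of $B$-modules, so each $h^i(K_\gamma)$ is upper semicontinuous in $\gamma$. This gives at once:

\begin{lemma}\label{lemFlat}
Let $K$ be a family on a point such that $b(K_\gamma)$ is constant, and let $K'$ be a direct summand of $K$. Then all the $h^i(K'_\gamma)$ are constant, and $H^i(K')$ is locally free with fibers $H^i(K'_\gamma)$.
\end{lemma}

\subsection{Operations}

\begin{defn}\label{defOp}
An \emph{operation} from $X$ to $Y$ is an expression $\Theta(K)$ with values in $D(Y)$, built in finitely many steps from a variable $K\in D(X)$ and from fixed simple perverse sheaves of geometric origin, by means of shifts, direct sums and the six operations. The variable may occur several times. The operation is \emph{numerical} if $Y$ is a point.
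\end{defn}

Operations can be evaluated on families. If $K'$ is a direct summand of $K$, then $\Theta(K')$ is a direct summand of $\Theta(K)$. This follows by induction on the expression, since a functor of either variance preserves retracts. For $\Theta$ numerical, the functions $h^i(\Theta(L))$ are upper semicontinuous on $R_B(X,r)$, as one checks on a resolution of singularities.

Jump loci were defined in the Introduction, using numerical operations. A point $N\in M_B(X,r)$ is isolated if and only if there are numerical operations $\Theta_1,\dots,\Theta_s$ such that $N$ is an isolated point of the \emph{level set}
\begin{equation}\label{eqLevel}
\Sigma=\{L\in M_B(X,r)\mid h^i(\Theta_j(L))=h^i(\Theta_j(N))\text{ for all } i,j\}.
\end{equation}

Fix a smooth compactification of $X$ with simple normal crossing boundary. As in \cite{BLW}, an irreducible local system is \emph{rigid} if it is an isolated point in the set of irreducible local systems having the same determinant and the same conjugacy classes of local monodromy around the boundary components.

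\begin{prop}\label{propIso}
The following local systems $N$ are isolated:

(1) the semisimple ones of geometric origin;

(2) the rigid ones with determinant of finite order and quasi-unipotent local monodromy around the boundary components.
\end{prop}

\begin{proof}
(1) Use the operations $\RHom(N_a,K)$, where $N_a$ runs over the irreducible summands of $N$. The level set is $\{N\}$.

(2) Let $\delta=\det N$. The function $h^0(X,L^{\otimes r}\otimes\delta^{-1})$ is the sum of $h^0(X,\det L\otimes\delta^{-1})$ and another upper semicontinuous function. Hence near $N$, its level set is contained in the locus $\det L\simeq\delta$.

Given a boundary component, choose a curve $\bar\Delta$ meeting it transversally at a general point $s$, and a rational function $z$ on $\bar\Delta$ with a simple zero at $s$. Shrink $\bar\Delta$ so that $\Delta=\bar\Delta\setminus\{s\}$ lies in $X$ and $z$ maps it to $\bP^1\setminus\{0,1,\infty\}$. Let $j:\Delta\to\bar\Delta$ be the inclusion. For a root of unity $\alpha$ and $k\ge1$, let $J_{\alpha,k}$ be the $(k-1)$-th symmetric power of the Legendre local system, twisted by the Kummer sheaf with monodromy $\alpha$ at $0$. It is irreducible and of geometric origin, and its monodromy at $0$ is one Jordan block of size $k$ with eigenvalue $\alpha$. If $\mu$ is the local monodromy of $L$, then the stalk at $s$ of $j_*\cHom(z^*J_{\alpha,k},L|_\Delta)$ has $h^0=\dim\ker(\mu-\alpha)^k$. Let $\alpha$ run over the eigenvalues occurring for $N$, and let $k\le r$. These numbers agree with the ones for $N$ only if the local monodromies are conjugate. So near $N$ a suitable level set lies in the set which defines rigidity.
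\end{proof}

\subsection{Monodromy at infinity}
The next proof is Grothendieck's argument for the local monodromy theorem.

\begin{prop}\label{propQU}
An isolated local system is quasi-unipotent.
\end{prop}

\begin{proof}
Let $N$ be isolated in the level set (\ref{eqLevel}), and let $g:\Delta\to X$ be a morphism from a curve. The representation $N$ is defined over a finitely generated ring. By \cite{C} there are a prime $\ell$ and an isomorphism $\bC\simeq\bar\bQ_\ell$ taking this ring into $\bZ_\ell$. We use it to view $N$ as a lisse $\ell$-adic sheaf.

Choose a finitely generated field $k\subset\bC$ over which $X$, a base point, $g$, the points at infinity of $\Delta$, and all the morphisms occurring in the $\Theta_j$ are defined. Each of the perverse sheaves occurring in the $\Theta_j$ is the intermediate extension of a summand of some $R^if_*\bar\bQ_\ell$. After enlarging $k$, they are therefore defined over $\bar k$ and isomorphic to their conjugates under $\mathrm{Gal}(\bar k/k)$. The six operations commute with Galois conjugation and with the comparison between \'etale and classical sheaves \cite[6.1]{BBD}. Hence every conjugate $N^\sigma$, with $\sigma\in\mathrm{Gal}(\bar k/k)$, lies in $\Sigma$.

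The trace of $N^\sigma$ on a fixed element of $\pi_1(X)$ is a continuous function of $\sigma$, and finitely many traces give coordinates on $M_B(X,r)$. Since $N$ is isolated in $\Sigma$, we get $N^\sigma\simeq N$ for all $\sigma$ in an open subgroup. Up to conjugation, the Galois group acts on the inertia group at a point at infinity of $\Delta$ through the cyclotomic character, which has open image. So the finite set of eigenvalues of the local monodromy of $g^*N$ is stable under $z\mapsto z^a$ for all $a$ in an open subgroup of $\hat\bZ^\times$. It therefore consists of roots of unity.
\end{proof}

\section{Local systems of curve origin}\label{secCurve}

We first give a normal form for sheaves of curve origin. We then show how to pass from a variety to a line, and from a line to a projective curve, without losing control of geometric origin.

\subsection{Transforms}
Let $C$ be a projective curve, and let $E=(E_i)$ be a finite tuple of local systems on $C$. A \emph{word} $w$ of length $k\ge0$ is a sequence of $k$ symbols, each of the form $i$ or $i^\vee$. It determines a local system $E^w$ on $C^k$, the external product of the corresponding $E_i$ and $E_i^\vee$. Let $p$ and $q$ be the projections from $C^k\times Y$ to $Y$ and to $C^k$. For $M\in D(C^k\times Y)$ of geometric origin, put
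$$
\Phi^w_M(E)=p_*(M\otimes q^*E^w)\in D(Y).
$$
A \emph{transform} with values on $Y$ is a finite direct sum of such expressions, regarded as a function of $E$. A fixed complex of geometric origin is a transform, with empty word. So is each $E_i$, with $M$ the constant sheaf on the diagonal of $C\times C$.

\begin{lemma}\label{lemTr}
Applying any of the six operations to transforms gives a transform, up to an isomorphism for each $E$.
\end{lemma}

\begin{proof}
The map $p$ is proper and $q^*E^w$ is locally constant. By base change and the projection formula, each of $f^*,f_*,f^!,f_!$ takes $\Phi^w_M$ to $\Phi^w_{M'}$, where $M'$ is obtained from $M$ by the same functor for $\mathrm{id}\times f$. By the K\"unneth formula, a tensor product corresponds to concatenating the words and tensoring the pullbacks of the kernels. Finally $\bD\Phi^w_M=\Phi^{w^\vee}_{\bD M}$, where $w^\vee$ is the dual word, and $\cHom(K,K')=\bD(K\otimes\bD K')$.
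\end{proof}

We use two theorems of Mochizuki \cite{M}. The pullback of a semisimple local system under a morphism of smooth varieties is semisimple. The direct image of a semisimple perverse sheaf under a projective morphism is a direct sum of shifted simple perverse sheaves.

\begin{lemma}\label{lemPres}$\;$

(1) If all $E_i$ are irreducible and $M$ is a shifted simple perverse sheaf, then $\Phi_M^w(E)$ is a direct sum of shifted simple perverse sheaves.

(2) For arbitrary $E$ and $M$, every constituent of $\Phi^w_M(E)$ is a direct summand of some $\Phi^{w'}_{M'}(F)$, where $F$ is the tuple of composition factors of the $E_i$, and $M'$ is a shifted constituent of $M$.

(3) Let $N_1,\dots,N_t$ be simple perverse sheaves of curve origin. There is a projective curve $C_0$ with the following property. On every projective curve $C$ dominating $C_0$ there is a tuple $E$ of irreducible local systems such that each $N_a$ is a direct summand of some $\Phi^{w_a}_{M_a}(E)$, with $M_a$ a shifted simple perverse sheaf.
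\end{lemma}

\begin{proof}
(1) Up to shift, $M$ is the intermediate extension of an irreducible local system $\cL$ on a smooth locally closed subvariety. Then $M\otimes q^*E^w$ is the intermediate extension of the tensor product of $\cL$ with the restriction of $q^*E^w$. That restriction is semisimple by Mochizuki's first theorem, so the tensor product is semisimple. Now apply the second theorem to $p$.

(2) The complex $\Phi^w_M(E)$ is a finite successive extension of complexes $\Phi^{w'}_{M'}(F)$ as in the statement. Apply (1).

(3) Consider the class of all constituents of all values of transforms. If $\rho:C\to C_0$ is finite, then by the trace map $\Phi^w_M(E)$ is a direct summand of $\Phi^w_{\rho^*M}(\rho^*E)$. Together with (2), this shows that any finitely many members of the class have the property stated in (3). By Lemma \ref{lemTr}, the result of applying one of the six operations to members of the class is then a direct summand of the value of a transform. So its constituents are again in the class. The class contains the irreducible local systems on projective curves and the constant sheaf on a point. Hence it contains all simple perverse sheaves of curve origin.
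\end{proof}

\begin{lemma}\label{lemClosed}
Let $\Phi$ be a transform with values on a smooth variety $X$, and fix the ranks $n_i$ of the $E_i$. There is a dense open $X'\subset X$ on which the cohomology sheaves of $\Phi(E)$ are locally constant for all $E$. For any irreducible local system $N$ on $X$, the set
$$
S=\Big\{E\in\prod_iR_B(C,n_i)\;\Big|\; N|_{X'}\text{ is a subquotient of }\cH^0(\Phi(E))|_{X'}\Big\}
$$
is Zariski closed.
\end{lemma}

\begin{proof}
Choose Whitney stratifications adapted to the kernels of $\Phi$, and take $X'$ such that the projections $p$ are stratified locally trivial over it. This works for all $E$, and also for families.

In an algebraic family of representations of $\pi_1(X')$ of constant rank, having $N$ as a subquotient is a closed condition. Indeed, the pairs of invariant subspaces $W_1\subset W_2$ such that $W_2/W_1$ has the character of $N$ form a closed subset of a finite union of flag bundles.

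Let $Y$ be an irreducible component of the closure of $S$. By generic freeness, the local systems $\cH^0(\Phi(E))|_{X'}$ form such a family over a smooth dense open $Y^\circ\subset Y$. As $S$ is dense in $Y$, we get $Y^\circ\subset S$. Any point of $Y$ is in the image of an affine curve $\Gamma\to Y$ that meets $Y^\circ$. Let $E_\Gamma$ be the corresponding family and put $H=\cH^0(\Phi(E_\Gamma))|_{X'}$. The quotient of $H$ by its torsion is a family of constant rank. Its general fiber has $N$ as a subquotient, hence all its fibers do. Its fiber at $\gamma$ is a quotient of $H/\mathfrak m_\gamma H$, which is a subsheaf of $\cH^0(\Phi(E_\gamma))|_{X'}$. Thus $Y\subset S$.
\end{proof}

\subsection{Middle convolution}
We recall what we need from \cite[Ch.~2, 3]{K}; see also \cite[\S1]{DR} and \cite[\S 3.2]{LLL}. Let $W\subset\bA^1$ be a dense open subset, let $\lambda\ne1$ be a root of unity, and let $\cK_\lambda$ be the Kummer sheaf on $\bG_m$ with monodromy $\lambda$. On $\{(x,y)\in W\times W\mid x\ne y\}$ consider the projections $p_1,p_2$ and the function $y-x$. Put
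$$
c_\lambda(G)=p_{2!}\big(p_1^*G\otimes(y-x)^*\cK_\lambda\big)[1].
$$
This is an operation. It restricts to an exact functor from local systems on $W$ to local systems on $W$, since the fibers of $p_2$ are non-compact and the monodromy around $x=y$ is a scalar different from $1$. The middle convolution $\MC_\lambda(G)$ is the quotient of $c_\lambda(G)$ given by the image of $R^1p_{2!}$ in $R^1p_{2*}$.

Let $G$ be irreducible of rank at least $2$. Then $\MC_\lambda(G)$ is irreducible, and $\MC_{\lambda^{-1}}\MC_\lambda(G)\simeq G$. Assume also that $\lambda^{\pm1}$ are not eigenvalues of any local monodromy of $G$. Write $J(\alpha,l)$ for a Jordan block of size $l$ with eigenvalue $\alpha$. The local monodromy of $\MC_\lambda(G)$ is then as follows.
\begin{itemize}
\item At a finite point, a block $J(\alpha,l)$ of $G$ contributes $J(\alpha\lambda,l)$ if $\alpha\neq1$, and $J(\lambda,l-1)$ if $\alpha=1$. All other blocks are $J(1,1)$.
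\item If the monodromy of $G$ at $\infty$ is a scalar $\beta\ne1$, then that of $\MC_\lambda(G)$ is semisimple, with eigenvalues among $\beta\lambda^{-1}$ and $\lambda^{-1}$.
\end{itemize}

\begin{prop}\label{propKatz}
Let $F$ be an irreducible quasi-unipotent local system on a dense open $V\subset\bP^1$. There is a projective curve $C_0$ such that, for every projective curve $C$ dominating $C_0$, there are an irreducible local system $E_0$ on $C$, a dense open $U\subset C$, and an operation $\Psi$ from $V$ to $U$ with the following properties:

(a) $\Psi$ restricts to an exact functor from local systems on $V$ to local systems on $U$;

(b) $E_0|_U$ is a quotient of $\Psi(F)$;

(c) $F$ lies in $\langle E_0\rangle$.
\end{prop}

\begin{proof}
Let $\nu(F)$ be the sum of the numbers $l-1$ over all Jordan blocks $J(\alpha,l)$ of $F$ at all points of $\bP^1\setminus V$. We use induction on $\nu(F)$.

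If $\nu(F)=0$, the local monodromies have finite order. Choose a finite map $C_0\to\bP^1$ whose ramification indices over $\bP^1\setminus V$ are divisible by these orders. Let $\rho:C\to C_0\to\bP^1$ be the composition, and put $U=\rho^{-1}(V)$ and $\Psi=\rho^*$. Then $\rho^*F$ extends to a local system on $C$, and we take for $E_0$ an irreducible quotient of it. Property (c) follows from Lemma \ref{lemDesc}.

Suppose $\nu(F)>0$, so that $F$ has rank at least $2$. Choose the coordinate so that $\infty\in V$, and let $s$ be a point where $F$ has a block $J(\alpha,l)$ with $l\ge2$. Let $W$ be obtained from $V$ by removing $\infty$ and one more point. There is a rank one local system $\chi$ of finite order on $W$ with monodromy $\alpha^{-1}$ at $s$ and non-trivial monodromy at $\infty$. Then $G=F|_W\otimes\chi$ has a block $J(1,l)$ at $s$, has non-trivial scalar monodromy at $\infty$, and satisfies $\nu(G)=\nu(F)$.

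Choose a root of unity $\lambda\neq 1$ such that $\lambda^{\pm1}$ are not local eigenvalues of $G$, and put $F'=\MC_\lambda(G)$. By the rules above, $F'$ is irreducible and quasi-unipotent, and $\nu(F')<\nu(F)$. Let $C_0,E_0,U,\Psi'$ be given by induction for $F'$, and put
$$
\Psi(K)=\Psi'\big(c_\lambda(K|_W\otimes\chi)\big).
$$
Then (a) is clear, and (b) holds because $F'$ is a quotient of $c_\lambda(G)$. Since $G$ is a quotient of $c_{\lambda^{-1}}(F')$, the local system $F$ lies in $\langle F'\rangle$, which gives (c).
\end{proof}

\begin{cor}\label{corCurve}
Every quasi-unipotent local system on a curve is of curve origin.
\end{cor}

\begin{proof}
Let $L$ be irreducible and quasi-unipotent. By Lemma \ref{lemDesc} we may shrink the curve, and so assume that it has a finite \'etale map $\pi$ to an open subset of $\bP^1$. Let $F$ be an irreducible quotient of $\pi_*L$. As $\pi_*=\pi_!$ is left adjoint to $\pi^*$, the local system $L$ embeds in $\pi^*F$. Apply Proposition \ref{propKatz} (c) to $F$.
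\end{proof}

\subsection{Restriction to a line}

\begin{prop}\label{propLine}
Let $V\subset\bA^d$ be an open subset containing $0$, with $d\ge1$. There is a line $\Lambda$ through $0$ with the following property. If $F$ is an irreducible local system on $V$ and $F|_{\Lambda\cap V}$ has a non-zero quotient of geometric origin, then $F$ is of geometric origin.
\end{prop}

\begin{proof}
Let $k\subset\bC$ be a countable algebraically closed field of definition of $V$. Take $\Lambda$ whose direction in $\bP^{d-1}$ is generic over $k$. Given $F$ as in the statement, there are a dense open $\Lambda^\circ\subset\Lambda\cap V$, a smooth projective morphism $f$ to $\Lambda^\circ$, and a non-zero map $F|_{\Lambda^\circ}\to R^if_*\bC$.

Now $\Lambda$, $\Lambda^\circ$ and $f$ are defined over a finitely generated $k$-subalgebra of $\bC$. Its spectrum gives a variety $T$ dominating $\bP^{d-1}$, together with a complex point $t_0$ which lies in every non-empty open subset defined over $k$. Let
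$$
Y=\{(t,x)\mid t\in T,\ x\in\Lambda_t\cap V\},
$$
with projections $\tau:Y\to T$ and $e:Y\to V$. The map $e$ is dominant. After shrinking $T$ over $k$, we may assume that $T$ is smooth, that $f$ extends to a smooth projective morphism to a dense open $Y^\circ\subset Y$, and that $\tau^\circ:Y^\circ\to T$ is a locally trivial fibration. Let $H$ be the resulting local system $R^if_*\bC$ on $Y^\circ$.

The sheaf $\cH^0(\tau^\circ_*\cHom(e^*F,H))$ is a local system on $T$, and its stalk at $t_0$ is non-zero. An irreducible subsystem $\chi$ gives a non-zero map $e^*F\otimes\tau^*\chi\to H$ on $Y^\circ$. Since $\pi_1(Y^\circ)\to\pi_1(Y)$ is surjective, the image extends to a quotient $I$ of $e^*F\otimes\tau^*\chi$ on $Y$. It is of geometric origin because $H$ is. The restriction of $I$ to the section $t\mapsto(t,0)$ is a non-zero quotient of a direct sum of copies of $\chi$. So $\chi$ is of geometric origin, and hence so is $I\otimes\tau^*\chi^\vee$. The latter receives a non-zero map from $e^*F$, and Lemma \ref{lemDesc} applies to its image.
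\end{proof}

\section{Geometric origin via de Rham moduli stacks}\label{secDR}

This section contains the step that produces geometric origin. Fix a projective curve $C$ and ranks $n_0,\dots,n_m$. Put
$$
G=\prod_{i=0}^m\GL_{n_i},\qquad R=\prod_{i=0}^mR_B(C,n_i).
$$
The group $G$ is its own Langlands dual. Points of $R$ are tuples $E=(E_0,\dots,E_m)$.

\subsection{The spectral action}
Let $\LS$ be the derived stack of $G$-bundles with connection on $C$. It is a quasi-smooth algebraic stack of finite type. Its classical truncation is $R_{DR}/G$, where $R_{DR}$ is the moduli scheme of framed connections. The Riemann--Hilbert correspondence is a $G$-equivariant analytic isomorphism between $R_{DR}$ and $R$, by \cite[Theorem 7.1]{S3}. We use it to identify their points, and we also identify constructible complexes with regular holonomic complexes.

We write $\Dmod(-)$ for the unbounded DG category of all $\cD$-modules. The universal connections give objects $\cE_i\in\QCoh(\LS)\otimes\Dmod(C)$. Each word $w$ of length $k$ then gives $\cE^w\in\QCoh(\LS)\otimes\Dmod(C^k)$.

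Let $\Bun$ be the stack of $G$-bundles on $C$. For each symbol $i$ or $i^\vee$ there is a Hecke functor $\Dmod(\Bun)\to\Dmod(\Bun\times C)$. It is given by pullback and pushforward along the stack of elementary modifications of the $i$-th vector bundle, whose two maps to $\Bun\times C$ are projective space bundles. By iteration one obtains functors
$$
H_w:\Dmod(\Bun)\to\Dmod(\Bun\times C^k)=\Dmod(\Bun)\otimes\Dmod(C^k).
$$
We need the following two facts from the unramified geometric Langlands correspondence. Shifts and duals are normalized so that they hold as written.

\begin{theorem}\label{thmGL}$\;$

(1) (Drinfeld--Gaitsgory, see \cite[Corollary 4.5.5]{G2} and \cite[I, II]{GLC}) There is a continuous action $\star$ of the monoidal category $\QCoh(\LS)$ on $\Dmod(\Bun)$ such that $H_w(A)\simeq\cE^w\star A$ for all $w$ and $A$.

(2) (\cite{GLC}, \cite{AGKRRV}) Let $E\in R$ have irreducible entries. There is a non-zero object $\Aut_E\in\Dmod(\Bun)$ with holonomic cohomology such that $P\star\Aut_E\simeq P_E\otimes\Aut_E$ for all $P\in\QCoh(\LS)$. Here $P_E$ is the derived fiber of $P$ at $E$.
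\end{theorem}

The object $\Aut_E$ is the Hecke eigensheaf which corresponds to the skyscraper sheaf at $E$ under the $\QCoh(\LS)$-linear Langlands equivalence. For $\GL_n$, Hecke eigensheaves were constructed earlier in \cite{FGV, G1}. The half-twist used in \cite{GLC} is removed by choosing a theta characteristic.

\subsection{Connected components of jump loci}

\begin{prop}\label{propHecke}
Let $Q$ be a transform with values on a point, let $\beta$ be an integer, and put
$$
Z=\{E\in R\mid b(Q(E))\ge\beta\}.
$$
Let $T$ be a union of connected components of $Z$. Assume that $T$ contains a tuple $E^*$ with irreducible entries, and that $E_0\simeq E_0^*$ for all $E\in T$. Then $E_0^*$ is of geometric origin.
\end{prop}

\begin{proof}
\emph{Step 1. A perfect complex with support $T$.} Write $Q=\bigoplus\Phi^w_M$, and define
$$
\cQ=\bigoplus R\Gamma_{dR}(C^k,M\otimes\cE^w)\in\QCoh(\LS).
$$
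This complex is perfect, because each $M$ is a coherent complex of $\cD$-modules and $C^k$ is proper. Its fiber at $E$ is $Q(E)$.

We may assume that $\beta$ is the minimum of $b(Q(E))$ on $Z$. Let $u$ and $v$ be the dimensions of the even and the odd cohomology of $Q(E)$ at a point where this minimum is attained, and let $u',v'$ be those at an arbitrary point $E'\in R$. The Euler characteristic of $M\otimes E^w$ depends on $E^w$ only through its rank, so $u'-v'=u-v$. Hence $E'\notin Z$ if and only if $u'<u$ and $v'<v$.

Let $\kappa$ be the rectangular partition with $u$ rows and $v$ columns. The Schur functor $S_\kappa$ kills a super vector space of dimension $(u'|v')$ if and only if the diagram of $\kappa$ contains the box $(u'+1,v'+1)$, by \cite[Corollaire 1.9]{D}. Therefore the perfect complex $P=S_\kappa(\cQ)$, a direct summand of $\cQ^{\otimes uv}$, has support exactly $Z$. In particular $Z$ is Zariski closed in $R_{DR}$.

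Connected components of an algebraic set are the same in the Zariski and in the Euclidean topology. So $T$ and $Z\setminus T$ are Zariski closed in $R_{DR}$ as well, and they are $G$-invariant since $G$ is connected. Their complements give an open cover of $\LS$, and $P$ vanishes on the intersection. Thus $P$ has a direct summand $P_T$ whose support is exactly $T$.

\smallskip
\emph{Step 2. Geometric objects.} Call an object of $\Dmod(\Bun\times C^k)$ \emph{geometric} if, for every smooth morphism $Y\to\Bun$ from a variety, its pullback to $Y\times C^k$ is a bounded regular holonomic complex of geometric origin. Direct summands of geometric objects are geometric. By base change and the description of the Hecke correspondences, $H_w$ preserves geometric objects. By Theorem \ref{thmGL} (1),
$$
\cQ\star A\simeq\bigoplus \mathrm{pr}_{\Bun *}\big(H_w(A)\otimes^! \mathrm{pr}_{C^k}^!M\big),
$$
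so $\cQ\star(-)$ preserves geometric objects. Hence so does $P_T\star(-)$, which is a direct summand of an iterate of this functor.

\smallskip
\emph{Step 3. A non-zero geometric object.} As $\Aut_{E^*}$ is non-zero and holonomic, there is a point $x:\Spec\bC\to\Bun$ with $x^!\Aut_{E^*}\ne0$. The morphism $x$ is affine and of finite type, so $\delta=x_!\bC$ is geometric by base change. Put $A=P_T\star\delta$. It is geometric by Step 2. Since $P_T$ is dualizable, Theorem \ref{thmGL} (2) gives
$$
\RHom(A,\Aut_{E^*})\simeq\RHom(\delta,P_T^\vee\star\Aut_{E^*})\simeq (P_T)_{E^*}^\vee\otimes x^!\Aut_{E^*}\neq0 .
$$
So $A\ne0$.

\smallskip
\emph{Step 4. The Hecke eigenvalue.} The object $H_0(A)=\cE_0\star A$ is geometric. It is non-zero: for $c\in C$ the vector bundle $\cE_{0,c}^\vee\otimes\cE_{0,c}$ on $\LS$ has the structure sheaf as a direct summand, so $\cE_{0,c}\star A\neq0$. Choose a point $y:\Spec\bC\to\Bun$ such that
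$$
K=(y\times\mathrm{id})^!H_0(A)\in\Dmod(C)
$$
is non-zero. Then $K$ is a complex of geometric origin on $C$. We show that all its constituents are isomorphic to $E_0^*$, which will finish the proof.

Consider the exact functor
$$
\Xi:\QCoh(\LS)\to\Dmod(C),\qquad \Xi(P')=(y\times\mathrm{id})^!\big((\cE_0\otimes P')\star\delta\big),
$$
so that $K=\Xi(P_T)$. Let $\iota$ be the inclusion into $\LS$ of the reduced closed substack defined by $T$. Since $\LS$ is quasi-smooth and of finite type, $P_T$ has finitely many non-zero cohomology sheaves, and they are coherent. Thus $P_T$ is a finite successive extension of shifts of sheaves $\iota_*\cF$.

By assumption, the map from this reduced substack to the stack of rank $n_0$ connections factors through the orbit of $E_0^*$, which is $B\bG_m$. Hence $\iota^*\cE_0\simeq\cL\boxtimes E_0^*$ for a line bundle $\cL$. By the projection formula,
$$
\Xi(\iota_*\cF)\simeq y^!\big(\iota_*(\cF\otimes\cL)\star\delta\big)\otimes_\bC E_0^*,
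$$
a direct sum of shifts of $E_0^*$. So $K$ is a finite successive extension of such sums, and every simple subquotient of its cohomology is isomorphic to $E_0^*$.
\end{proof}

\section{Isolated local systems}\label{secProofs}

We now prove the theorems stated in the Introduction, beginning with the main one.

\begin{proof}[Proof of Theorem \ref{thmMain}]
A semisimple local system of geometric origin is of curve origin by definition, and it is isolated by Proposition \ref{propIso} (1).

Conversely, let $N=N_1\oplus\dots\oplus N_t$ be of curve origin, with all $N_a$ irreducible. Assume that $N$ is an isolated point of the level set $\Sigma$ in (\ref{eqLevel}), defined by numerical operations $\Theta_1,\dots,\Theta_s$. We may assume $d=\dim X\ge1$, and by symmetry it is enough to show that $N_1$ is of geometric origin.

\smallskip
\emph{Step 1. Reduction to a projective curve.} Choose a dense open $X^\circ\subset X$ and a finite \'etale map $\pi:X^\circ\to V$ onto an open neighborhood $V$ of $0$ in $\bA^d$. Let $\Lambda$ be a line as in Proposition \ref{propLine}. Let $F$ be an irreducible quotient of $\pi_*(N_1|_{X^\circ})$, and let $L$ be an irreducible quotient of $F|_{\Lambda\cap V}$. Then $L$ is quasi-unipotent, by Proposition \ref{propQU}.

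Fix a projective curve $C$ which dominates both the curve given by Proposition \ref{propKatz} for $L$ and the curve given by Lemma \ref{lemPres} (3) for $N_1,\dots,N_t$. Let $E_0^*$, $U\subset C$ and $\Psi_0$ be the local system, the open subset and the operation provided by Proposition \ref{propKatz}. Let $n_0$ be the rank of $E_0^*$. Define an operation from $X$ to $U$ by
$$
\Psi(K)=\Psi_0\big(\pi_*(K|_{X^\circ})|_{\Lambda\cap V}\big).
$$
By exactness, $\Psi(N)$ is a local system on $U$ having $E_0^*|_U$ as a quotient.

It suffices to prove that $E_0^*$ is of geometric origin. Indeed, then so is $L$ by Proposition \ref{propKatz} (c), and so is $F$ by Proposition \ref{propLine}. Finally so is $N_1$, since $N_1|_{X^\circ}$ embeds in $\pi^*F$.

\smallskip
\emph{Step 2. A minimal presentation.} By the choice of $C$, there are irreducible local systems $E_1,\dots,E_m$ on $C$ and transforms $\Phi_a=\Phi^{w_a}_{M_a}$, with $M_a$ a shifted simple perverse sheaf, such that $N_a$ is a direct summand of $\Phi_a(E_1,\dots,E_m)$ for every $a$. Among all such data on $C$, choose one for which $\sum_{i\ge1} n_i^2$ is minimal, where $n_i$ is the rank of $E_i$.

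Let $X'\subset X$ be as in Lemma \ref{lemClosed}, for all the $\Phi_a$ at once. Let $S\subset\prod_{i\ge1}R_B(C,n_i)$ be the set of tuples $E'$ such that $N_a|_{X'}$ is a subquotient of $\cH^0(\Phi_a(E'))|_{X'}$ for every $a$. It is non-empty, and it is closed by Lemma \ref{lemClosed}.

Every $E'\in S$ has irreducible entries. Otherwise Lemma \ref{lemPres} (2) would give data of the same kind for the tuple of composition factors of $E'$, with a smaller sum of squares of ranks. It now follows from Lemma \ref{lemPres} (1) that
\begin{equation}\label{eqS}
E'\in S\quad\Longleftrightarrow\quad N_a\text{ is a direct summand of }\Phi_a(E')\text{ for every }a .
\end{equation}

\smallskip
\emph{Step 3. A jump locus on the curve.} Add a variable $E_0$ of rank $n_0$, and let $R=\prod_{i=0}^mR_B(C,n_i)$. Regard the $\Phi_a$ as functions of $E=(E_0,\dots,E_m)$, and put $\Phi=\bigoplus_a\Phi_a$. Define
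\begin{equation}\label{eqQ}
\begin{split}
Q(E)=\;&\bigoplus_a\RHom\big(\Phi_a(E),\Phi_a(E)\big)\;\oplus\;\bigoplus_j\Theta_j\big(\Phi(E)\big)\\
&\oplus\;\RHom\big(\Psi(\Phi(E)),E_0|_U\big).
\end{split}
\end{equation}
By Lemma \ref{lemTr}, $Q$ is a transform with values on a point. Let $O\subset R_B(C,n_0)$ be the orbit of $E_0^*$, which is closed because $E_0^*$ is irreducible. Let $\beta$ be the maximum of $b(Q(E))$ on $O\times S$, and put
$$
Z=\{E\in R\mid b(Q(E))\ge\beta\},\qquad T=Z\cap(O\times S).
$$
Then $T$ is non-empty and closed. All its tuples have irreducible entries, and their $0$-th entry is isomorphic to $E_0^*$. By Proposition \ref{propHecke}, it remains only to prove that $T$ is a union of connected components of $Z$.

\smallskip
\emph{Step 4. Curves in $Z$ that meet $T$ stay in $T$.} Let $\Gamma=\Spec B$ be an affine curve with a morphism $\gamma\mapsto E_\gamma$ to $Z$, and let $o\in\Gamma$ be a point with $E_o\in T$. We claim that $E_\gamma\in T$ for all $\gamma$. Since $T$ is closed, we are free to replace $\Gamma$ by a connected affine \'etale neighborhood of $o$, and in particular to shrink it around $o$.

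We have $b(Q(E_\gamma))\ge\beta$ for all $\gamma$, with equality at $o$. By semicontinuity we may assume that equality holds everywhere. Lemma \ref{lemFlat} then applies to every direct summand of the family $Q(E_\Gamma)$, obtained by evaluating (\ref{eqQ}) on the family $E_\Gamma$.

In particular $\End(\Phi_a(E_\Gamma))$ is a finite $B$-algebra whose fiber at $o$ is $\End(\Phi_a(E_o))$. By (\ref{eqS}), this fiber contains an idempotent with image $N_a$. Idempotents lift in finite algebras over a henselian local ring. So after passing to an \'etale neighborhood, we obtain a direct summand $N_{a,\Gamma}$ of $\Phi_a(E_\Gamma)$ with fiber $N_a$ at $o$.

After shrinking $\Gamma$, the family $N_{a,\Gamma}$ is a local system of free $B$-modules. To see this, choose a finite triangulation of a compactification of $X$ adapted to the boundary and to $N_{a,\Gamma}$. We need finitely many perfect complexes, the stalks, to be locally free modules in degree $0$, and finitely many generization maps between them to be isomorphisms. These are open conditions on $\Gamma$, and they hold at $o$. Shrinking again, we may assume that all the $N_{a,\gamma}$ and all the $E_{0,\gamma}$ are irreducible.

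Put $N_\Gamma=\bigoplus_aN_{a,\Gamma}$. It is a direct summand of $\Phi(E_\Gamma)$, so $\Theta_j(N_\Gamma)$ is a direct summand of $Q(E_\Gamma)$. By Lemma \ref{lemFlat}, the numbers $h^i(\Theta_j(N_\gamma))$ are constant. The $N_\gamma$ are semisimple, so $\gamma\mapsto N_\gamma$ is a morphism from $\Gamma$ to $M_B(X,r)$ with image in $\Sigma$. It passes through the isolated point $N$ of $\Sigma$, hence it is constant. Each morphism $\gamma\mapsto N_{a,\gamma}$ to the Betti moduli space therefore has finite image, and is constant too. Thus $N_a$ is a direct summand of $\Phi_a(E_\gamma)$ for all $a$ and $\gamma$. By (\ref{eqS}), we get $(E_{1,\gamma},\dots,E_{m,\gamma})\in S$.

Likewise $\RHom(\Psi(N_\Gamma),E_{0,\Gamma}|_U)$ is a direct summand of $Q(E_\Gamma)$. Since $N_\gamma\simeq N$, Lemma \ref{lemFlat} shows that
$$
\dim\Hom\big(\Psi(N),E_{0,\gamma}|_U\big)
$$
is independent of $\gamma$. It is non-zero at $o$, by Step 1. So every $E_{0,\gamma}|_U$ is one of the finitely many irreducible quotients of $\Psi(N)$. The morphism $\gamma\mapsto E_{0,\gamma}$ to $M_B(C,n_0)$ is therefore constant, that is, $E_{0,\gamma}\in O$. This proves the claim.

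Any two points of a variety lie in the image of an affine curve. By the claim, every irreducible component of $Z$ that meets $T$ is contained in $T$. Hence $T$ is a union of connected components of $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmCurve}]
An isolated local system on a curve is quasi-unipotent by Proposition \ref{propQU}, hence of curve origin by Corollary \ref{corCurve}. Apply Theorem \ref{thmMain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmRigid}]
The local system is isolated by Proposition \ref{propIso} (2), so Theorem \ref{thmMain} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmRk2}]
By Theorem \ref{thmMain} and Proposition \ref{propQU}, it is enough to show that an irreducible quasi-unipotent local system $N$ on $X$ is of curve origin in the cases considered. By Lemma \ref{lemDesc}, we may replace $X$ by a smooth variety dominating it, and $N$ by an irreducible quotient of its pullback.

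Suppose that $X$ is projective and dominated by a product of curves. We may then assume that $X$ is smooth, projective, and has a birational morphism to a product of projective curves. Such a morphism induces an isomorphism of fundamental groups. So $N$ is the pullback of an external product of local systems on the curves.

Suppose that $N$ has rank one. Let $\bar X$ be a smooth compactification with normal crossing boundary, and let $\mathrm{alb}:\bar X\to A$ be its Albanese map. The surjection $H_1(X,\bZ)\to H_1(A,\bZ)$ splits, and the loops around the boundary generate a subgroup of finite index in its kernel. Hence $N\simeq\chi\otimes\mathrm{alb}^*\psi$, where $\chi$ has finite order and $\psi$ is a rank one local system on $A$. There is a morphism from a projective curve $C$ to $A$ such that the sum map $C^k\to A$ is surjective for large $k$. The pullback of $\psi$ to $C^k$ is an external product. So $\psi$ is of curve origin by Lemma \ref{lemDesc}, and so is $N$.

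Suppose that $N$ has rank two. Write $\det N\simeq\chi\otimes\mathrm{alb}^*\psi$ as above. We may kill $\chi$ on a finite \'etale cover and twist $N$ by the pullback of a square root of $\psi^{-1}$. Thus we may assume that the monodromy lies in $\SL_2(\bC)$. If it is not Zariski dense, then $N$ has a quotient of rank one on a finite \'etale cover, and we are done by the previous case. If it is Zariski dense, then by \cite[Theorem 2]{CS} there are two possibilities. Either $N$ is the pullback of a tautological local system on a polydisk Shimura stack, and then it comes from a family of abelian varieties and is of geometric origin. Or $N$ is pulled back from a smooth Deligne--Mumford curve. In the second case, after a dominant base change, $N\simeq f^*L$ for a dominant morphism $f$ from $X$ to a curve. Some curve in $X$ dominates the target of $f$, so $L$ is quasi-unipotent. By Corollary \ref{corCurve}, $L$ is of curve origin, and hence so is $N$.
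\end{proof}

\end{document}
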